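\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Solving the boolean Pythagorean Triples problem via Invariant Means}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
The \emph{boolean Pythagorean Triples problem} asks whether every colouring of
$\NN=\{1,2,\dots\}$ with two colours has a monochromatic solution of
$a^2+b^2=c^2$. Heule, Kullmann and Marek showed that it does, by a computation
with a proof of almost 200 terabytes. We give a short proof that uses neither
computation nor any fact about prime numbers. Its tools are invariant means,
Bochner's theorem and Bessel's inequality. The proof shows that some finite
interval $\{1,\dots,n\}$ already forces a monochromatic solution. It does not
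recover the exact threshold $n=7825$ found by the computation.
\end{abstract}

\section{Introduction}

Averaging is a standard way of finding monochromatic configurations in Ramsey
theory: one chooses a distribution on the configurations and shows that a
positive proportion of them is monochromatic. For quadratic equations, the
estimates needed usually come from analytic number theory. In this paper we
choose a distribution with so much symmetry that they come from orthogonality
instead. We do two things:
\begin{enumerate}
\item We describe an averaging operator on $\QQ$ that commutes with all
M\"obius maps.
\item We use it to give a short solution of the boolean Pythagorean Triples
problem.
\end{enumerate}

By a \emph{Pythagorean triple} we mean a solution of $a^2+b^2=c^2$ in $\NN$.
Erd\H{o}s and Graham asked whether every finite colouring of $\NN$ has a
monochromatic one. We prove the case of two colours.

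\begin{theorem}\label{thm:main}
Whenever $\NN$ is partitioned into two parts, one part contains a Pythagorean
triple. Consequently the same holds for $\{1,\dots,n\}$ once $n$ is large
enough.
\end{theorem}

This is due to Heule, Kullmann and Marek~\cite{HKM}. Their Theorem~1 says more,
namely that the least such $n$ is $7825$. \emph{We fall short of that numerical
statement}: we prove neither that $n=7825$ suffices nor that $n=7824$ does not.
What we prove in full is the answer to the problem for $\NN$, which is also the
case $k=2$ of \cite[Conjecture~1]{HKM}.

Two proofs of Theorem~\ref{thm:main} without SAT solving appeared in 2026.
Leng~\cite{Leng}, who attributes the argument to ChatGPT, reduces the problem
to three pair correlations. He estimates them using the higher order Fourier
analysis of multiplicative functions of Frantzikinakis and Host~\cite{FH}, and
concentration estimates going back to Frantzikinakis, Klurman and
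Moreira~\cite{FKM}. Wesley~\cite{Wesley} has an elementary proof, which
according to Xiao~\cite{Xiao} combines linear algebra and counting with a short
finite matrix verification. We know that proof only from this account, so we
cannot compare it with ours in detail. Our proof needs no finite verification
and no theory of multiplicative functions. All three correlations are handled
by one proposition, which is proved here from textbook facts.

The reduction to pair correlations in Section~\ref{sec:encode} is Leng's, and
our three limits are the counterparts of his. Bochner's theorem was brought to
such problems in~\cite{FH}, where the hypotenuse is removed by a form of
K\'atai's orthogonality criterion~\cite{Katai}. Lemma~\ref{lem:vdc} below, a
variant of van der Corput's trick, plays that role here. Averages on $\QQ$
invariant under affine maps were used in Ramsey theory by Bergelson and
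Moreira~\cite{BM}, and the splitting in Section~\ref{sec:split} is familiar
from exchangeable and strongly stationary processes~\cite{Jenvey}. What we
believe to be new is the use of the operator of Section~\ref{sec:steps},
together with Lemma~\ref{lem:key}.

\section{Preliminaries}

\paragraph{\bf Means.}
A \emph{mean} on a set is a linear functional $M$ on the bounded complex
functions such that $M1=1$, and $Mg\ge0$ whenever $g\ge0$. We also write
$M_t\,g(t)$ for $Mg$. Every mean satisfies $|Mg|\le M|g|\le\sup|g|$ and
$|Mg|^2\le M|g|^2$. An iterated mean $M_sM_t\,g(s,t)$, evaluated from the
inside, is again a mean. We never exchange the order of two means.

Every commutative semigroup carries a mean that is invariant under its
translations~\cite{Day}. Fix such means $\Lambda$ on $(\NN,\cdot)$, $M^+$ on
$(\QQ,+)$ and $M^\times$ on $\QQ^\times$. From now on $M$ is the mean on $\QQ$
given by $Mg=M^\times_xM^+_y\,g(xy)$. The inner mean makes $M$ invariant under
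translations and the outer one under dilations, so
\begin{equation}\label{eq:affine}
M_t\,g(pt+q)=M_t\,g(t)\qquad(p\in\QQ^\times,\ q\in\QQ).
\end{equation}
In particular finite sets have mean zero, and hence $Mg=0$ whenever
$\sum_t|g(t)|^2<\infty$. An expression that is undefined at finitely many
points of $\QQ$ is given the value $0$ there.

\paragraph{\bf Positive Definite Functions.}
A function $\Phi$ on a countable abelian group $G$ is \emph{positive definite}
if $\sum_{i,j}z_i\bar z_j\Phi(x_i/x_j)\ge0$ for all finite families $x_i\in G$,
$z_i\in\mathbb{C}$. A \emph{character} is a homomorphism from $G$ to the unit
circle. Bochner's theorem \cite[Section~1.4.3]{Rudin} says that a positive
definite $\Phi$ has the form $\Phi(x)=\int\xi(x)\,d\sigma(\xi)$ for a unique
finite positive measure $\sigma$ on the characters. If $\Phi(1)=1$, we regard
$\xi$ as a random character and write $\Phi(x)=\EE\,\xi(x)$.

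\paragraph{\bf Orthogonality.}
For random variables we put $\ip{U}{W}=\EE[U\overline W]$ and
$\|W\|^2=\ip WW$. Equations between random variables hold almost surely.
Bessel's inequality says that $\sum_i|\ip{W}{U_i}|^2\le\|W\|^2$ if the $U_i$
are pairwise orthogonal and have norm at most~$1$.

\section{Averaging over Small Steps}\label{sec:steps}

We average over a walk on $\QQ$ that moves from $w$ to $w+1/t$, with $t$
distributed according to $M$. For a bounded function $g$ on $\QQ$ put
\[
Pg(w)=M_t\,g(w+1/t),\qquad A_K=\frac{P+P^2+\dots+P^K}{K}.
\]
For fixed $k$ and $w$, the map $g\mapsto P^kg(w)$ is a mean. If $g$ is
square-summable, then $Pg=0$ everywhere. In particular, changing finitely many
values of $g$ does not change $Pg$.

\begin{lemma}\label{lem:mobius}
Let $\gamma$ be a M\"obius map with rational coefficients, and let $w\in\QQ$
not be its pole. Then $P^k(g\circ\gamma)(w)=P^kg(\gamma(w))$ for all $k\ge1$.
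\end{lemma}

\begin{proof}
The M\"obius map $t\mapsto1/(\gamma(w+1/t)-\gamma(w))$ fixes $\infty$, so it
has the form $pt+q$ with $p\neq0$. Thus $\gamma(w+1/t)=\gamma(w)+1/(pt+q)$, and
\eqref{eq:affine} gives the case $k=1$. The rest follows by induction, since
$P$ ignores the value at the pole.\qed
\end{proof}

\begin{lemma}\label{lem:vdc}
Let $e$ map $\QQ$ into a Hilbert space, with $\|e(w)\|\le2$. Suppose that for
every $j\ge1$ the function
\[
c_j(w)=\big(P^j\ip{e(w)}{e(\cdot)}\big)(w)
\]
is square-summable. Then $\big(A_K\ip{e(\cdot)}{W}\big)(w_0)\to0$ as
$K\to\infty$, for every vector $W$ and every $w_0\in\QQ$.
\end{lemma}

\begin{proof}
Put $w_k=w_0+1/t_1+\dots+1/t_k$, and let $N=M_{t_1}\cdots M_{t_K}$. For
$1\le i<k\le K$ we have $N\ip{e(w_i)}{e(w_k)}=P^ic_{k-i}(w_0)=0$. Hence the
vector $v=\frac1K\sum_{k=1}^Ke(w_k)$ satisfies $N\|v\|^2\le4/K$. The quantity
in question equals $N\ip vW$, so its modulus is at most
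$2\|W\|/\sqrt K$.\qed
\end{proof}

\section{A Solution of the boolean Pythagorean Triples Problem}

The proof has five steps: encode, lift, split, decorrelate, and solve. We
encode the colouring as a positive definite function on $\QQ^\times$, and lift
this function to a random character of rational functions. The values of the
character on linear polynomials split into a common part and orthogonal
remainders. The remainders decorrelate along the walk, so only the common part
survives, and its contribution turns out to be a probability.

\subsection{Encode}\label{sec:encode}

For $d\in\{1,-1\}$ let
\[
S_d(w)=\frac{2w}{1+dw^2}.
\]
Thus $S_1$ is the sine and $S_{-1}$ the tangent of the angle $2\arctan w$.

\begin{proposition}\label{prop:main}
Let $\varphi$ be positive definite on $\QQ^\times$ with $\varphi(1)=1$, and let
$d\in\{1,-1\}$. If $w_0=0$ or $S_d(w_0)=1$, then $A_K(\varphi\circ S_d)(w_0)$
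converges to a non-negative real number as $K\to\infty$.
\end{proposition}

We first deduce Theorem~\ref{thm:main}. Write the partition as
$f\colon\NN\to\{1,-1\}$, and put
\[
\varphi(\pm a/b)=\Lambda_x\,f(ax)f(bx)\qquad(a,b\in\NN).
\]
This is well defined because $\Lambda$ is invariant, and $\varphi(1)=1$. It is
positive definite: writing $r_i=\pm a_i/b$ with a common denominator, we get
$\sum_{i,j}z_i\bar z_j\varphi(r_i/r_j)=\Lambda_x|\sum_iz_if(a_ix)|^2$.

A fraction $w=m/n\notin\{0,1,-1\}$ in lowest terms gives the Pythagorean triple
$(a,b,c)=(|n^2-m^2|,\,|2mn|,\,n^2+m^2)$. With $\gamma(w)=(1+w)/(1-w)$ we have
\[
b/c=|S_1(w)|,\qquad b/a=|S_{-1}(w)|,\qquad a/c=|S_1(\gamma(w))|.
\]
Let $D(w)$ be the $\Lambda$-mean of the set of $x$ for which $(ax,bx,cx)$ is
monochromatic. For three signs, $1+f_1f_2+f_1f_3+f_2f_3$ is $4$ if they agree
and $0$ otherwise. Therefore
\[
4D(w)=1+\varphi(S_1(w))+\varphi(S_{-1}(w))+\varphi(S_1(\gamma(w))).
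\]
Since $\gamma(0)=1$, Lemma~\ref{lem:mobius} gives
\[
4A_KD(0)=1+A_K(\varphi\circ S_1)(0)+A_K(\varphi\circ S_{-1})(0)
+A_K(\varphi\circ S_1)(1).
\]
As $S_1(1)=1$, Proposition~\ref{prop:main} applies to all three averages, and
\begin{equation}\label{eq:quarter}
\lim_{K\to\infty}A_KD(0)\ge\tfrac14 .
\end{equation}
So $D$ is not identically zero, and there is a monochromatic triple. The
statement about $\{1,\dots,n\}$ follows by K\H{o}nig's lemma.

It remains to prove Proposition~\ref{prop:main}. We fix $\varphi$, $d$ and
$w_0$ as in its statement, and write $S=S_d$.

\subsection{Lift}

Let $T$ be an indeterminate. For a non-zero rational function $R\in\QQ(T)$ put
\[
\Phi(R)=M_t\,\varphi(R(t)).
\]
This extends $\varphi$ to the group $\QQ(T)^\times$. It is positive definite,
because $\sum_{i,j}z_i\bar z_j\varphi(R_i(t)/R_j(t))\ge0$ for all but finitely
many $t$. Let $\xi$ be a random character of $\QQ(T)^\times$ with
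$\EE\,\xi(R)=\Phi(R)$.

Let $\FF$ be the $\sigma$-algebra generated by the values $\xi(r)$ at the
constants $r\in\QQ^\times$. These values span a dense subspace of $L^2(\FF)$,
by the Stone--Weierstrass theorem. We have
\begin{equation}\label{eq:link}
\EE[h\,\xi(R)]=M_t\,\EE[h\,\xi(R(t))]
\qquad(h\in L^2(\FF),\ R\in\QQ(T)^\times).
\end{equation}
Indeed, for $h=\xi(r)$ this is the definition of $\Phi(rR)$, and both sides are
bounded linear functionals of $h$.

\subsection{Split}\label{sec:split}

For $a\in\QQ$ put $X_a=\xi(T-a)$. An \emph{affine map} is a map
$\alpha(x)=px+q$ with $p\in\QQ^\times$ and $q\in\QQ$.

\begin{lemma}\label{lem:split}
There is a random variable $X$ with $|X|\le1$ and the following properties.
\begin{enumerate}
\item[(i)] $\EE[hX_a\overline X]=\EE[h|X|^2]$ for all $a\in\QQ$ and
$h\in L^2(\FF)$.
\item[(ii)] For $W\in L^2$ let
$\beta_W(a)=\sup_{r\in\QQ^\times}|\ip{W}{\xi(r)(X_a-X)}|$. Then
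$\sum_{a\in\QQ}\beta_W(a)^2\le\|W\|^2$.
\item[(iii)] For $r\in\QQ^\times$, the number
$\ip{X_aX_b-X^2}{\xi(r)(X_{a'}X_{b'}-X^2)}$ does not change when one affine map
is applied to all of $a,b,a',b'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The moments
\begin{equation}\label{eq:moments}
\EE\Big[\xi(r)\prod_iX_{a_i}\overline{X_{b_i}}\Big]
=M_t\,\varphi\Big(r\prod_i\frac{t-a_i}{t-b_i}\Big)
\end{equation}
do not change when an affine map $\alpha$ is applied to all $a_i$ and $b_i$:
substitute $\alpha(t)$ for $t$ and use \eqref{eq:affine}. Affine maps take any
pair of distinct points to any other. So for each $h\in L^2(\FF)$, the number
$\EE[hX_a\overline{X_b}]$ is the same for all $a\ne b$.

Let $\kappa$ be this number for $h=1$; it is real by symmetry. For a finite set
$F\subset\QQ$ let $X_F$ be the average of the $X_a$ with $a\in F$. Then
\[
\ip{X_F}{X_G}=\kappa+(1-\kappa)\frac{|F\cap G|}{|F||G|},
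\qquad\text{so}\qquad
\|X_F-X_G\|^2\le\frac2{|F|}+\frac2{|G|}.
\]
Thus $X_F$ has a limit $X$ in $L^2$ as $|F|\to\infty$, and $|X|\le1$. Averaging
$\EE[hX_a\overline{X_b}]$ over $b$, over $a$, or over both gives
\[
\EE[hX_a\overline{X_b}]=\EE[hX_a\overline X]=\EE[hX\overline{X_b}]
=\EE[h|X|^2]\qquad(a\ne b).
\]
This contains (i). It also shows that, for any choice of constants $r_a$, the
vectors $\xi(r_a)(X_a-X)$ are pairwise orthogonal, with squared norm
$1-\|X\|^2\le1$. So (ii) is Bessel's inequality.

For (iii), replace $X$ by $X_F$ and expand into moments of the form
\eqref{eq:moments}. The result does not change when $\alpha$ is applied to
$a,b,a',b'$ and $F$. Now let $|F|\to\infty$; both $X_F$ and $X_{\alpha(F)}$
tend to $X$.\qed
\end{proof}

\subsection{Decorrelate}

Call $w\in\QQ$ \emph{regular} if $w\ne0$ and $1+dw^2\ne0$. For regular $w$ we
have the addition formula
\begin{equation}\label{eq:addition}
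S\Big(w+\frac{1+dw^2}{T-dw}\Big)=S\Big(\frac{wT+1}{T-dw}\Big)
=S(w)\,\frac{(T-dw)(T+1/w)}{T^2+d},
\end{equation}
because $(T-dw)^2+d(wT+1)^2=(1+dw^2)(T^2+d)$. The left side describes one step
of the walk, and the denominator $T^2+d$ on the right does not depend on $w$.
After applying $\xi$ we would like to replace both linear factors by $X$. The
error in the numerator is
\[
e(w)=\xi(S(w))\,\big(X_{dw}X_{-1/w}-X^2\big).
\]
We put $e(w)=0$ if $w$ is not regular.

\begin{lemma}\label{lem:key}
This function $e$ satisfies the hypotheses of Lemma~\ref{lem:vdc}. More
precisely, $\sum_w|c_j(w)|^2\le8$ for every $j\ge1$.
\end{lemma}

\begin{proof}
Clearly $\|e(w)\|\le2$. The inner product $\ip{e(w)}{e(w')}$ involves four
points. We choose coordinates in which only one of them depends on $w$. For
regular $w$ write
\[
w'=w-(w+d/w)\lambda .
\]
This is an affine function of $\lambda$ that sends $0$ to $w$. By
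Lemma~\ref{lem:mobius},
\[
c_j(w)=N_\lambda\ip{e(w)}{e(w')},
\]
where $N$ is the mean $g\mapsto P^jg(0)$. Note that $N$ does not depend on $w$.

For all but finitely many $\lambda$ the point $w'$ is regular. The affine map
$x\mapsto w(dw-x)/(1+dw^2)$ then sends $dw,\,-1/w,\,dw',\,-1/w'$ to
\[
0,\qquad1,\qquad\lambda,\qquad
\mu=\mu(w,\lambda)=\frac{(1-\lambda)w^2}{(1-\lambda)w^2-d\lambda},
\]
respectively. For the last point use $ww'=(1-\lambda)w^2-d\lambda$ and
$1+dww'=(1-\lambda)(1+dw^2)$. Put $V=X_0X_1-X^2$ and $r=S(w')/S(w)$.
Lemma~\ref{lem:split}(iii) gives
\[
\ip{e(w)}{e(w')}=\ip{V}{\xi(r)(X_\lambda X_\mu-X^2)}.
\]
Since $X_\lambda X_\mu-X^2=X(X_\lambda-X)+X_\lambda(X_\mu-X)$, it follows that
\[
|\ip{e(w)}{e(w')}|\le
\beta_{V\overline X}(\lambda)+\beta_{V\overline{X_\lambda}}(\mu(w,\lambda)).
\]
By Lemma~\ref{lem:split}(ii) the first term is square-summable in $\lambda$, so
its $N$-mean is zero. For fixed $\lambda\notin\{0,1\}$ the value
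$\mu(w,\lambda)$ determines $w^2$, so it is taken by at most two $w$. Using
Lemma~\ref{lem:split}(ii) again, we get for every finite set $F$ of regular
points
\[
\sum_{w\in F}|c_j(w)|^2
\le N_\lambda\sum_{w\in F}\beta_{V\overline{X_\lambda}}(\mu(w,\lambda))^2
\le2\|V\|^2\le8 .
\]
As $c_j$ vanishes at the points that are not regular, the lemma follows.\qed
\end{proof}

\subsection{Solve}\label{sec:solve}

We now prove Proposition~\ref{prop:main}. Put
\[
Y=\xi(T^2+d),\qquad\eta=\EE[X^2\overline Y\mid\FF],\qquad B=\{\eta=1\}\in\FF .
\]
For $h\in L^2(\FF)$ let $g_h(w)=\EE[h\,\xi(S(w))]$. Then $|g_h|\le\|h\|$ and
\[
\varphi\circ S=g_{1-\one_B}+g_{\one_B}.
\]
For regular $w$, equations \eqref{eq:affine}, \eqref{eq:link} and
\eqref{eq:addition} give
\begin{equation}\label{eq:step}
\begin{aligned}
Pg_h(w)&=M_t\,g_h\Big(w+\frac{1+dw^2}{t-dw}\Big)
=\EE\big[h\,\xi(S(w))\,X_{dw}X_{-1/w}\overline Y\big]\\
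&=g_{\eta h}(w)+\ip{e(w)}{\bar hY}.
\end{aligned}
\end{equation}

\subsubsection*{Outside $B$.}
By \eqref{eq:step}, at all regular points
\[
g_{(1-\eta)h}=(g_h-Pg_h)+\ip{e(\cdot)}{\bar hY}.
\]
Apply $A_K$ and evaluate at $w_0$. The first term telescopes and has modulus at
most $2\|h\|/K$. The second tends to zero by Lemmas~\ref{lem:vdc}
and~\ref{lem:key}. So $A_Kg_{(1-\eta)h}(w_0)\to0$ for every $h\in L^2(\FF)$.

The indicator of $\{|1-\eta|>1/n\}$ has the form $(1-\eta)h$, and it tends to
$1-\one_B$ in $L^2$ as $n\to\infty$. Since $|A_Kg_h|\le\|h\|$ uniformly in $K$,
we conclude that $A_Kg_{1-\one_B}(w_0)\to0$.

\subsubsection*{Inside $B$.}
We have $\EE[\one_BX^2\overline Y]=\Pr(B)$ and $|X^2\overline Y|\le1$, so
$X^2=Y$ on $B$. In particular $|X|=1$ on $B$. Lemma~\ref{lem:split}(i) now
gives $\EE[\one_BX_a\overline X]=\Pr(B)$, so $X_a=X$ on $B$ for every $a$.

Let $g=g_{\one_B}$. The first line of \eqref{eq:step} shows that $Pg=g$ at all
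regular points. Hence $P^2g=Pg$ everywhere, and $A_Kg(w_0)=Pg(w_0)$ for all
$K$. It remains to see that this number is non-negative.

If $S(w_0)=1$, then $w_0$ is regular and $Pg(w_0)=g(w_0)=\Pr(B)$.

If $w_0=0$, we use $S(1/T)=2T/(T^2+d)$ and the fact that $Y=X_0^2=\xi(T^2)$ on
$B$. By \eqref{eq:link},
\[
Pg(0)=\EE[\one_B\,\xi(2/T)]=\EE[\one_Bu],
\qquad\text{where } u=\EE[\xi(2/T)\mid\FF].
\]
By \eqref{eq:link} and \eqref{eq:affine}, the number
$\EE[hu]=M_t\,\EE[h\,\xi(2/t)]$ does not change when $h\in L^2(\FF)$ is
replaced by $\xi(r)h$. So $\xi(r)u=u$ for all $r\in\QQ^\times$, and $u$
vanishes outside the event
\[
I=\{\xi(r)=1\text{ for all }r\in\QQ^\times\}\in\FF .
\]
Therefore
$Pg(0)=\EE[\one_{B\cap I}u]=M_t\,\EE[\one_{B\cap I}\,\xi(2/t)]=\Pr(B\cap I)$.

In both cases $A_K(\varphi\circ S)(w_0)$ converges to a probability. This
proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:main}.\qed

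\section{Further Results}

The argument gives two more facts. The first is also implicit in~\cite{Leng}.
The constant $1/4$ in it is the proportion expected for a random colouring.

\begin{corollary}
For every two-colouring of $\NN$ and every $\theta<1/4$, there are infinitely
many pairwise non-proportional Pythagorean triples $(a,b,c)$ such that the set
of $x$ with $(ax,bx,cx)$ monochromatic has $\Lambda$-mean greater
than~$\theta$.
\end{corollary}

\begin{proof}
Each ratio $b/c$ comes from finitely many $w$. If $D\le\theta$ outside a finite
set, then $A_KD(0)\le\theta$ for all $K$, contrary to \eqref{eq:quarter}.\qed
\end{proof}

The second is the partition regularity of Pythagorean pairs, first proved
in~\cite{FKM} with the analytic tools mentioned in the introduction.

\begin{corollary}
Every finite colouring of $\NN$ has a Pythagorean triple whose legs share a
colour, and one in which a leg and the hypotenuse share a colour.
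\end{corollary}

\begin{proof}
Some colour class $C$ has $\delta=\Lambda\one_C>0$. Put
$\varphi(\pm a/b)=\delta^{-1}\Lambda_x\one_C(ax)\one_C(bx)$. This function is
positive definite with $\varphi(1)=1$. The function $\varphi-\delta$ arises in
the same way from $\one_C-\delta$, so it is positive definite too. Uniqueness
in Bochner's theorem gives $\Pr(I)\ge\delta$. By \eqref{eq:link} with
$h=\one_I$, every $\xi(R)$ equals $1$ on $I$, so $I\subseteq B$. Hence the
limits found in Section~\ref{sec:solve} are at least $\delta$. So for each
$d\in\{1,-1\}$ there is $w\notin\{0,1,-1\}$ with $\varphi(S_d(w))>0$, and a
suitable multiple of the triple given by $w$ is as required.\qed
\end{proof}

\section{Conclusions}

We showed that two colours cannot avoid Pythagorean triples. The only
arithmetic used was Euclid's parametrisation and the addition formula
\eqref{eq:addition}, and all cancellation came from Bessel's inequality and the
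symmetry of the walk. Because it relies on invariant means and compactness, the
proof as written gives no numerical bound, and we know of no way to obtain the
exact value $7825$ other than by computation. Two colours were needed only in
Section~\ref{sec:encode}, to express the indicator of a monochromatic triple
through pair correlations. It would be interesting to know whether
Lemma~\ref{lem:key} has an analogue for triple correlations, which is what an
extension of this method to more colours seems to require.

\begin{thebibliography}{11}

\bibitem{BM}
V.~Bergelson and J.~Moreira.
Ergodic theorem involving additive and multiplicative groups of a field and
$\{x+y,xy\}$ patterns. arXiv:1307.6242, 2013.

\bibitem{Day}
M.~M. Day.
Amenable semigroups.
\emph{Illinois J. Math.}, 1:509--544, 1957.

\bibitem{FH}
N.~Frantzikinakis and B.~Host.
Higher order Fourier analysis of multiplicative functions and applications.
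\emph{J. Amer. Math. Soc.}, 30:67--157, 2017.

\bibitem{FKM}
N.~Frantzikinakis, O.~Klurman, and J.~Moreira.
Partition regularity of Pythagorean pairs. arXiv:2309.10636, 2023.

\bibitem{HKM}
M.~J.~H. Heule, O.~Kullmann, and V.~W. Marek.
Solving and verifying the boolean Pythagorean triples problem via
Cube-and-Conquer. In \emph{SAT 2016}, LNCS 9710, pages 228--245.
Springer, 2016. arXiv:1605.00723.

\bibitem{Jenvey}
E.~Jenvey.
Strong stationarity and de Finetti's theorem.
\emph{J. Anal. Math.}, 73:1--18, 1997.

\bibitem{Katai}
I.~K\'atai.
A remark on a theorem of H.~Daboussi.
\emph{Acta Math. Hungar.}, 47:223--225, 1986.

\bibitem{Leng}
J.~Leng.
A new proof of two-color partition regularity of Pythagorean triples.
arXiv:2609.34676, 2026.

\bibitem{Rudin}
W.~Rudin.
\emph{Fourier Analysis on Groups}. Interscience, 1962.

\bibitem{Wesley}
Wesley. Preprint, 2026. Cited after~\cite{Xiao}.

\bibitem{Xiao}
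R.~Xiao.
Pythagorean pairs in boxes of prime powers. arXiv:2610.11965, 2026.

\end{thebibliography}

\end{document}
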